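\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Seg}{\mathcal{S}}
\newcommand{\Ring}{\mathcal{R}}

\title{Online Survivable Network Design without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online survivable network design problem, an undirected graph with edge costs is known in advance, and pairs of vertices arrive one by one, each asking for at most $k$ edge-disjoint paths. Edges must be bought immediately and cannot be returned. Gupta, Krishnaswamy, and Ravi [STOC'09, SICOMP'12] gave an $\widetilde O(k\log^3 n)$-competitive algorithm, and Hajiaghayi and Seddighin [2026] obtained a polylogarithmic ratio when a factor $1+\eps$ of the connectivity may be lost. Both algorithms are randomized, and both need the requests to be independent of their random choices.

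This paper gives a deterministic $O(k\polylog n)$-competitive algorithm for arbitrary pairs and arbitrary requirements. It runs in polynomial time for every $k$. To our knowledge, no deterministic polylogarithmic ratio was known on general graphs even for $k=2$. The same method gives a deterministic $O(\eps^{-1}\polylog n)$ ratio with connectivity loss $1+\eps$. It also handles requests that name an arbitrary set of at most $k$ failed edges, for which our ratio is optimal up to the polylogarithmic factor.
\end{abstract}

\section{Introduction}
\label{sec:intro}

An instance of the \emph{online survivable network design problem} (online SNDP) consists of an undirected graph $G=(V,E)$ with $n$ vertices, $m$ edges and costs $c:E\to\mathbb{Q}_{\ge0}$, followed by a sequence of requests. A request $(s,t,r)$ asks for $r$ edge-disjoint paths between $s$ and $t$. The algorithm maintains a growing set $H\subseteq E$ that serves all the requests seen so far, and each edge can be bought only once. It is \emph{$\rho$-competitive} if $c(H)$ never exceeds $\rho$ times the cost of the cheapest subgraph serving the same requests. We write $k$ for the largest requirement.

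Offline, the problem has a $2$-approximation algorithm due to Jain~\cite{Jain01}. Online, the case $k=1$ is the Steiner forest problem, whose competitive ratio is $\Theta(\log n)$ and is attained by a deterministic algorithm~\cite{IW91,BC97}. For larger $k$, Gupta, Krishnaswamy, and Ravi~\cite{GKR12} obtained the ratio $\widetilde O(k\log^3 n)$ in time $m^{O(k)}$. Hajiaghayi and Seddighin~\cite{HS26} recently gave a polynomial-time algorithm, and showed that the factor $k$ disappears if each pair accepts a $1/(1+\eps)$ fraction of its requirement.

These algorithms for $k\ge2$ rely on randomness. They draw a low-stretch spanning tree at the start and buy its fundamental cycles, and their guarantees hold in expectation for a request sequence fixed in advance. If a user chooses the next request after looking at the network that has been built, the guarantees no longer apply. Deterministic algorithms have no such restriction. They are known when one augments a fixed spanning graph by one unit~\cite{NUW22,GS26,GHL26}, when the costs are metric~\cite{GKR12}, and when half of the connectivity may be lost~\cite{DEHLS18}. For arbitrary pairs in general graphs, however, we are not aware of any deterministic algorithm with a polylogarithmic ratio for any $k\ge2$.

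We resolve the deterministic case by matching the ratio of Gupta et al.\ up to polylogarithmic factors. On simple graphs, our algorithm is $O(k\log^8 n\log\log n)$-competitive, and its running time is polynomial even when $k$ is part of the input.

\subsection{Related Work}
\label{sec:related}

Online network design begins with the Steiner tree algorithm of Imase and Waxman~\cite{IW91} and the Steiner forest algorithm of Berman and Coulston~\cite{BC97}. Many later results reduce the network problem to online set cover, for which Alon, Awerbuch, Azar, Buchbinder, and Naor~\cite{AAABN09} gave a deterministic algorithm. Their potential function has one term for every element that might arrive, so it needs the set system to be written down in advance.

For higher connectivity, the best understood case is augmentation of a fixed $k$-edge-connected spanning graph. Naor, Umboh, and Williamson~\cite{NUW22} gave a deterministic $O(\log n)$-competitive algorithm for weighted tree augmentation. Their consequence for online SNDP with $k=2$ is randomized, since it uses the random tree of~\cite{GKR12}. Garg and Subramanian~\cite{GS26} treated every base connectivity, and Garg, Hommelsheim, and Lindermayr~\cite{GHL26} reached the optimal ratio $O(\log n)$ for weighted links. Without a base graph, Dehghani et al.~\cite{DEHLS18} showed that a greedy algorithm has a polylogarithmic ratio when it is allowed to lose a factor of about two in connectivity.

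In \emph{bulk-robust} network design, introduced by Adjiashvili, Stiller, and Zenklusen~\cite{ASZ15}, the sets of edges that may fail together are listed explicitly. Chekuri and Jain~\cite{CJ23} gave offline approximation algorithms for this model when the failure sets are small.

\subsection{Result and Contribution}
\label{sec:results}

Parallel edges are allowed throughout. We abbreviate
\[
\Gamma=\log^6 n\cdot\log^2 m\cdot\log\log n .
\]

\begin{theorem}[Main Result]
\label{thm:main}
Online SNDP has a deterministic polynomial-time $O(k\,\Gamma)$-competitive algorithm. The algorithm does not need to know $k$ in advance.
\end{theorem}

The factor $k$ can be traded for a small loss in connectivity. This is a deterministic counterpart of the result of~\cite{HS26}.

\begin{theorem}
\label{thm:eps}
For every rational $0<\eps\le1$, there is a deterministic polynomial-time online algorithm that gives each request $(s,t,r)$ at least $\lceil r/(1+\eps)\rceil$ edge-disjoint paths. Its cost is $O(\eps^{-1}\log(2k)\,\Gamma)$ times the optimum for the full requirements.
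\end{theorem}

Both results come from the online version of bulk-robust network design. A \emph{fault request} is a triple $(s,t,Q)$ with $Q\subseteq E$, and $H$ serves it if $H\setminus Q$ contains an $s$--$t$ path. The failure sets $Q$ are revealed only when they arrive.

\begin{theorem}
\label{thm:bulk}
For fault requests with $|Q|\le k$, where $k\ge 1$, there is a deterministic polynomial-time $O(k\,\Gamma)$-competitive algorithm. No deterministic algorithm has a ratio below $k+1$.
\end{theorem}

Several ingredients are borrowed. Repairing cuts by buying cycles through online set cover is the approach of~\cite{GKR12}. Hajiaghayi and Seddighin~\cite{HS26} test a cycle by the parity of its intersection with a cut, and they convert slack in connectivity into a discount in cost. We use a signed version of their test and the same discount. We limit the effect of a failure set by the low congestion of the paths that represent our trees, as Chen, Laekhanukit, Liao, and Zhang~\cite{CLLZ22} do for offline group connectivity. Our rounding combines the scheme of~\cite{AAABN09} with the matrix pessimistic estimators of Wigderson and Xiao~\cite{WX08}.

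The new ingredient is a single polynomial-size family of cycles with two properties. It contains a cheap solution for \emph{every} request sequence, so no random tree has to be drawn. Moreover, its cycles can be encoded as short integer vectors, and its cuts as matrices of small trace, so that one matrix potential controls all $m^{O(k)}$ cuts at once.

Our polylogarithmic factor is larger than the randomized one, and we do not remove the factor $k$ for exact connectivity.

\section{Technique: Overview and Intuition}
\label{sec:overview}

Suppose that $H$ connects $s$ to $t$ but $H\setminus Q$ does not, and let $S$ be the component of $s$ in $H\setminus Q$. Give a walk one point whenever it leaves $S$ along an edge of $H$, and subtract one point whenever it enters $S$ along an edge of $H$. Every closed walk inside $H$ scores zero. On the other hand, an optimal solution has an $s$--$t$ path that avoids $Q$. Going to $t$ in $H$ and returning along this path scores one. Hence the algorithm can make progress by buying closed walks of nonzero score, and this is a set cover problem.

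The first obstacle is to choose the sets. The fundamental cycles of one tree will not do, because an adversary who knows the tree can aim at the edges that it stretches badly. We instead fix a short path $\pi(u,v)$ for every pair of vertices and offer \emph{all} the triangles formed by these paths, together with one closed walk per edge. Take any hierarchical clustering of $G$, viewed as a tree whose edges are routed by $\pi$. Each of its fundamental cycles is a sum of offered walks of comparable total cost. The score is additive, so if the cycle has nonzero score, then so does one of these walks. The tree embedding is therefore needed only in the analysis, where it may be chosen after all the requests are known.

The second obstacle is that there are $m^{O(k)}$ possible cuts, which are too many for the deterministic set cover algorithm. We take the paths $\pi$ from $O(\log n)$ spanning trees and break them into \emph{segments}. Each offered walk consists of $O(\log n)$ segments, and each edge lies in $O(\log^2 n)$ segments. The score is now an inner product between a sparse vector for the walk and a vector with $O(k\log^2 n)$ nonzero entries for the cut. We round the fractional solution so that, after scaling, the quadratic form of the bought walks is nearly as large as the fractional one in every direction. A single matrix exponential suffices for this.

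One detail keeps the dependence on $k$ linear. A segment can score as much as $k$, so the squared length of the cut vector can be of order $k^2$. However, a segment with score outside $\{-1,0,1\}$ cannot lie in $H$. We may thus remove its coordinate from the inner product and test it separately.

\section{Preliminary}
\label{sec:prelim}

We assume that $G$ is connected and loopless, that $n\ge4$, and that $G$ itself serves every request. We also assume that all costs are positive. For Theorems~\ref{thm:main}--\ref{thm:bulk} this loses only a factor of two. Indeed, we may buy all the free edges, ignore the requests that they serve, and then give them cost $c_{\min}/m$, where $c_{\min}$ is the least positive cost. As soon as some request is not ignored, the optimum is at least $c_{\min}$. We write $\dist$ for the shortest-path metric of $(G,c)$, and logarithms are to base two.

\paragraph{Online Steiner Forest.}
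We use the following algorithm to keep each requested pair connected.

\begin{theorem}[\cite{BC97}]
\label{thm:bc}
Online Steiner forest has a deterministic polynomial-time $O(\log n)$-competitive algorithm.
\end{theorem}

The cut relaxation of Steiner forest has integrality gap at most $2$~\cite{GW95}. So if a subgraph $H^*$ has $\sigma$ edge-disjoint paths for every pair, the forest built by Theorem~\ref{thm:bc} costs $O(\log n)\cdot c(H^*)/\sigma$.

\paragraph{Trees.}
The algorithm uses the Ramsey spanning trees of Abraham, Chechik, Elkin, Filtser, and Neiman, with their parameter set to $\lceil\log n\rceil$.

\begin{theorem}[\cite{ACEFN20}]
\label{thm:ramsey}
There is a deterministic polynomial-time algorithm that finds $O(\log n)$ spanning trees of $G$ such that, for all $u,v\in V$, one of the trees has a $u$--$v$ path of cost at most $\gamma\cdot\dist(u,v)$, where $\gamma=O(\log n\log\log n)$.
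\end{theorem}

The analysis also uses the embedding of Fakcharoenphol, Rao, and Talwar. Scale the costs so that they all exceed $1$. A \emph{hierarchy} is a sequence $\mathcal P_0,\dots,\mathcal P_h$ of partitions of $V$, each refining the next, in which $\mathcal P_0$ consists of singletons, $\mathcal P_h=\{V\}$, and every cluster of $\mathcal P_i$ has diameter $O(2^i)$ in $\dist$. Let $j(u,v)$ be the least $i$ for which $u$ and $v$ lie in the same cluster of $\mathcal P_i$.

\begin{theorem}[\cite{FRT04}]
\label{thm:frt}
There is a distribution over hierarchies such that $\Exp[2^{j(u,v)}]=O(\log n)\cdot\dist(u,v)$ for all $u\ne v$.
\end{theorem}

\subsection{Segments of a Tree}

The next decomposition is standard; compare the top trees of~\cite{AHLT05}. We include a proof.

\begin{lemma}
\label{lem:segments}
Given a tree on $n$ vertices, one can find in polynomial time a family of paths, called segments, such that every edge lies in $O(\log n)$ segments and every path of the tree is a concatenation of $O(\log n)$ segments.
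\end{lemma}

\begin{proof}
A \emph{piece} is a subtree with at least one edge, in which at most two leaves are marked. We start with the whole tree and no marks. A piece with $p\ge2$ edges is split at a non-leaf vertex $w$ into its \emph{branches}. A branch consists of a component left after deleting $w$, together with the edge joining it to $w$. Each branch keeps its old marks, and $w$ is marked in all of them.

A centroid of the piece is not a leaf, and each branch at the centroid has at most $(p+1)/2\le3p/4$ edges. If the piece has at most one mark, let $w$ be a centroid. If it has two marks, let $w$ be the vertex nearest to a centroid on the path between them. The marks are leaves, so $w$ is an inner vertex of this path, and the marks fall into different branches. Each of these two branches lies within a branch at the centroid, so it has at most $3p/4$ edges. Every other branch has one mark, and is split at its own centroid in the next step unless it is a single edge. Thus every branch is a piece, and the recursion has depth $O(\log n)$.

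The segments are the single edges and, for each piece with two marks, the path between the marks. An edge lies in at most one piece of each depth, and hence in $O(\log n)$ segments.

Consider a piece whose recursion has height $\ell$. The path from any of its vertices $v$ to a mark $b$ is a concatenation of at most $\ell+1$ segments. This is clear for a single edge. Otherwise, either the path lies in one branch, or it consists of a path from $v$ to the mark $w$ of one branch followed by the segment from $w$ to $b$. Induction applies in both cases. Finally, take any path with at least two edges and the smallest piece containing it. The vertex $w$ of that piece divides the path into two paths, each of which lies in a branch and ends at a mark.
\end{proof}

\section{Algorithm}
\label{sec:algorithm}

We describe an algorithm for fault requests $(s,t,Q)$ with $|Q|\le f$, where $f\ge1$ is known.

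\paragraph{Paths and Segments.}
Compute the trees of Theorem~\ref{thm:ramsey}. For each pair $u,v$, fix a $u$--$v$ path $\pi(u,v)$ of cost at most $\gamma\cdot\dist(u,v)$ in one of them. We take $\pi(v,u)$ to be the reverse of $\pi(u,v)$, and $\pi(u,u)$ to be empty. Let $\Seg$ consist of the segments of all these trees and all the single edges of $G$, each with a fixed direction. Every edge lies in $O(\log^2 n)$ members of $\Seg$. Fix a decomposition of each $\pi(u,v)$ into $O(\log n)$ segments.

\paragraph{Rings.}
The family $\Ring$ of \emph{rings} consists of the following closed walks:
\begin{itemize}
\item for each edge $e=uv$, the \emph{edge ring} formed by $e$ and $\pi(v,u)$;
\item for each set of three vertices $u,v,w$, the \emph{triangle} formed by $\pi(u,v)$, $\pi(v,w)$ and $\pi(w,u)$.
\end{itemize}
Each ring has one fixed direction, and $|\Ring|\le m+n^3$. The cost $c(C)$ of a ring $C$ is the cost of its edges, counted with multiplicity. Its \emph{vector} $a_C\in\mathbb Z^{\Seg}$ records, for each segment, the number of times it appears forwards in the decomposition of $C$ minus the number of times it appears backwards. This vector has $O(\log n)$ nonzero entries, each of absolute value at most $3$. Hence
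\begin{equation}
\label{eq:norm}
\|a_C\|_2^2=O(\log n).
\end{equation}

\paragraph{Cut Matrices.}
Let $H\subseteq E$ and $S\subseteq V$. The \emph{score} of an edge $e$ traversed from $u$ to $v$ is $\one_S(u)-\one_S(v)$ if $e\in H$, and $0$ if $e\notin H$. The score $z(W)$ of a walk $W$ is the sum of the scores of its steps. In particular,
\begin{equation}
\label{eq:telescope}
z(W)=\one_S(u)-\one_S(v)\qquad\text{for every walk $W$ from $u$ to $v$ inside $H$.}
\end{equation}
A segment $g$ is \emph{heavy} if $|z(g)|\ge2$. Define $\zeta\in\{-1,0,1\}^{\Seg}$ by $\zeta_g=0$ if $g$ is heavy and $\zeta_g=z(g)$ otherwise. With $\mathbf e_g$ denoting a unit vector, the \emph{cut matrix} is
\[
Z(H,S)=\zeta\zeta^{\top}+\sum_{g\text{ heavy}}\mathbf e_g\mathbf e_g^{\top}.
\]
It is integral and positive semidefinite. We say that a vector $a$ \emph{hits} a matrix $Z$ if $a^\top Za>0$, and that a ring hits $Z$ if its vector does.

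Algorithm~\ref{alg:main} keeps one run of the Steiner forest algorithm and one run of a subroutine \textsc{Cover} for the entire request sequence. The subroutine knows the vectors and costs of the rings. Whenever it receives a matrix, it enlarges its set of selected rings so that one of them hits the matrix. Initially $H=\emptyset$.

\begin{algorithm}[ht]
\caption{Serving a fault request $(s,t,Q)$.}
\label{alg:main}
\begin{algorithmic}[1]
\State Give $(s,t)$ to the algorithm of Theorem~\ref{thm:bc}, and add its solution $F$ to $H$.
\While{$H\setminus Q$ has no $s$--$t$ path}
  \State Let $S$ be the vertex set of the component of $s$ in $H\setminus Q$.
  \State Give $Z(H,S)$ to \textsc{Cover}.
  \State Add the edges of all newly selected rings to $H$.
\EndWhile
\end{algorithmic}
\end{algorithm}

\section{Analysis: Rings and Cut Matrices}
\label{sec:analysis}

\paragraph{The Subroutine as a Black Box.}
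We need the following guarantee, which is proved in Section~\ref{sec:cover}. A \emph{fractional cover} of a sequence of matrices is an assignment of weights $y_i\ge0$ to the vectors such that, for each matrix, the vectors that hit it have total weight at least $1$.

\begin{lemma}[Covering]
\label{lem:cover}
Let $A,B$ be positive integers, and let $a_1,\dots,a_N\in\mathbb Z^d$ be vectors with $\|a_i\|_2^2\le A$ and positive rational costs $c_i$. Suppose that integral positive semidefinite $d\times d$ matrices of trace at most $B$ arrive online, each hit by some $a_i$. There is a deterministic algorithm \textsc{Cover} that maintains a growing set of vectors hitting all the matrices seen so far, at cost
\[
O\bigl(AB\log(2d)\log(2N)\bigr)\cdot\sum_i c_iy_i
\]
for every fractional cover $y$ of these matrices. Its running time is polynomial in $A$, $B$ and the input size.
\end{lemma}

To apply it, we prove two properties.
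\begin{enumerate}
\item (Lemma~\ref{lem:matrix}) Each cut matrix has trace $O(f\log^2 n)$. It is hit by every ring of nonzero score, and by no ring that already lies in $H$.
\item (Lemma~\ref{lem:fractional}) Any feasible subgraph yields a cheap fractional cover of all the cut matrices that the algorithm produces.
\end{enumerate}
Together they give the general form of our result.

\begin{theorem}[Network Design via Rings]
\label{thm:general}
Algorithm~\ref{alg:main} runs in polynomial time and serves every fault request with $|Q|\le f$. Let $\sigma\ge1$ be an integer, and let $H^*\subseteq E$ be such that $H^*\setminus Q$ contains $\sigma$ edge-disjoint $s$--$t$ paths for every request $(s,t,Q)$ seen so far. Then
\[
c(H)=O(f\,\Gamma/\sigma)\cdot c(H^*).
\]
\end{theorem}

\begin{proof}
Since $G$ serves every request, Lemma~\ref{lem:fractional} with $H^*=E$ and $\sigma=1$ shows that each cut matrix is hit by some ring. By \eqref{eq:norm} and Lemma~\ref{lem:matrix}, we may run \textsc{Cover} with $A=O(\log n)$ and $B=O(f\log^2 n)$. We may assume $f\le m$, and both $N=|\Ring|$ and $d=|\Seg|$ are polynomial in $m$.

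After each call, some selected ring hits the current matrix. By Lemma~\ref{lem:matrix}, this ring did not lie in $H$. Hence each iteration adds an edge to $H$, and there are at most $m$ iterations in total. When the loop stops, the request is served.

By Lemmas~\ref{lem:cover} and~\ref{lem:fractional}, the selected rings cost
\[
O(f\log^3 n\log^2 m)\cdot O(\gamma\log^2 n)\cdot c(H^*)/\sigma=O(f\,\Gamma/\sigma)\cdot c(H^*).
\]
The forest $F$ adds $O(\log n)\cdot c(H^*)/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:eps}]
For each $j\ge0$, a separate copy of Algorithm~\ref{alg:main} with $f=2^{j+1}$ and solution $H_j$ handles the requests $(s,t,r)$ with $2^j\le r<2^{j+1}$. We buy the union of the sets $H_j$. Put $q=r$ for Theorem~\ref{thm:main} and $q=\lceil r/(1+\eps)\rceil$ for Theorem~\ref{thm:eps}. While $H_j$ has an $s$--$t$ cut $Q$ with $|Q|<q$, we find one by a maximum flow computation and issue the fault request $(s,t,Q)$. Each such request enlarges $H_j$, so the process stops after at most $m$ of them. By Menger's theorem, $H_j$ then contains $q$ edge-disjoint $s$--$t$ paths.

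Let $H^*$ be an optimal solution for the full requirements. At least $r-|Q|$ of its $r$ edge-disjoint $s$--$t$ paths avoid $Q$. For Theorem~\ref{thm:main}, we apply Theorem~\ref{thm:general} with $\sigma=1$. The values of $f$ over the copies in use sum to at most $4k$, so the total cost is $O(k\,\Gamma)\cdot c(H^*)$.

For Theorem~\ref{thm:eps}, we have $|Q|<r/(1+\eps)$, and so $r-|Q|>\eps r/2\ge\eps2^{j-1}$. We may thus take $\sigma=\lceil\eps2^{j-1}\rceil$ for copy $j$, which gives $f/\sigma\le4/\eps$. At most $\log(2k)$ copies are in use.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
The upper bound is Theorem~\ref{thm:general} with $f=k$ and $\sigma=1$. If $k$ is unknown, we use one copy for each power of two, as above.

For the lower bound, join $s$ and $t$ by $k+1$ parallel edges of unit cost. As long as $|H|\le k$, the adversary issues $(s,t,H)$. The algorithm eventually buys all $k+1$ edges. The last failure set contains all the earlier ones and misses some edge, and this edge alone serves every request.
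\end{proof}

\subsection{Properties of a Cut Matrix}

\begin{lemma}
\label{lem:matrix}
Let $|Q|\le f$, let $S$ be the vertex set of a component of $H\setminus Q$, and let $Z=Z(H,S)$. Then
\begin{enumerate}
\item[(a)] $\tr Z=O(f\log^2 n)$;
\item[(b)] every ring $C$ with $z(C)\ne0$ hits $Z$;
\item[(c)] no ring whose edges all lie in $H$ hits $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace of $Z$ equals the number of segments of nonzero score. Every edge of $H$ with exactly one end in $S$ belongs to $Q$, so each such segment contains an edge of $Q$. An edge lies in $O(\log^2 n)$ segments, which proves (a).

For a ring $C$ with vector $a$, we have
\[
z(C)=\sum_{g\in\Seg}a_g\,z(g)
\qquad\text{and}\qquad
a^\top Za=\langle\zeta,a\rangle^2+\sum_{g\text{ heavy}}a_g^2 .
\]
If $a_g\ne0$ for some heavy $g$, then $C$ hits $Z$. Otherwise $\langle\zeta,a\rangle=z(C)$, and so $a^\top Za=z(C)^2$. This proves (b). If $C$ lies in $H$, then \eqref{eq:telescope} shows that none of its segments is heavy and that $z(C)=0$. This proves (c).
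\end{proof}

\subsection{Bounding the Cost of a Fractional Cover}

\begin{lemma}
\label{lem:fractional}
Suppose that $H^*\setminus Q$ contains $\sigma$ edge-disjoint $s$--$t$ paths for every request $(s,t,Q)$ seen so far. Then the cut matrices produced so far have a fractional cover of cost $O(\gamma\log^2 n)\cdot c(H^*)/\sigma$.
\end{lemma}

\begin{proof}
Let $F$ be the current solution of the Steiner forest algorithm, and give each edge the weight $w_e=\one_F(e)+\one_{H^*}(e)/\sigma$. By the remark after Theorem~\ref{thm:bc},
\[
\sum_e w_ec_e=O(\log n)\cdot c(H^*)/\sigma.
\]
By Theorem~\ref{thm:frt}, we can fix a hierarchy with
\begin{equation}
\label{eq:frt}
\sum_{e=uv}w_e\,2^{j(u,v)}=O(\log^2 n)\cdot c(H^*)/\sigma .
\end{equation}
Choose one vertex in each cluster, and let $p_i(v)$ be the vertex chosen in the cluster of $\mathcal P_i$ that contains $v$. Thus $p_0(v)=v$.

\emph{The cover.} Consider an edge $e=uv$, and put $j=j(u,v)$ and $p=p_j(u)=p_j(v)$. Let $\Ring(e)$ consist of the edge ring of $e$ and the triangles on the triples
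\[
(u,v,p),\qquad (u,p_i(u),p_{i+1}(u)),\qquad (v,p_i(v),p_{i+1}(v))\qquad(0\le i<j).
\]
We omit the triples with a repeated vertex. The closed walk of such a triple is empty or follows one path out and back, so it always has score zero. Define
\[
y_C=\sum_{e:\,C\in\Ring(e)}w_e .
\]

\emph{Its cost.} The edge ring of $e$ costs at most $(1+\gamma)c_e$. A triple with index $i$ lies in one cluster of $\mathcal P_{i+1}$, so its triangle costs $O(\gamma2^i)$. Likewise, the triangle on $(u,v,p)$ costs $O(\gamma2^j)$. Hence the rings of $\Ring(e)$ cost $O(\gamma(c_e+2^j))$ in total, and \eqref{eq:frt} gives the claimed bound on $\sum_C c(C)y_C$.

\emph{Its feasibility.} Fix a matrix $Z(H,S)$ produced for a request $(s,t,Q)$, where $H$ is the solution at that moment, and let $z$ be its score function. Call an edge $e$ \emph{quiet} if every ring in $\Ring(e)$ has score zero. By Lemma~\ref{lem:matrix}(b), it suffices to show that the edges that are not quiet have total weight at least $1$.

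Write $\omega(u,v)=z(\pi(u,v))$, so that $\omega(v,u)=-\omega(u,v)$, and put
\[
\psi(v)=\sum_{i=0}^{h-1}\omega\bigl(p_i(v),p_{i+1}(v)\bigr).
\]
Let $e=uv$ be quiet, with $j$ and $p$ as above. For $0\le i<j$ we have
\[
\omega(u,p_{i+1}(u))=\omega(u,p_i(u))+\omega(p_i(u),p_{i+1}(u)).
\]
Hence $\omega(u,p)$ is the sum of the first $j$ terms of $\psi(u)$, and the same holds for $v$. The remaining terms of $\psi(u)$ and $\psi(v)$ agree. Using the triple $(u,v,p)$, we obtain
\[
\psi(u)-\psi(v)=\omega(u,p)-\omega(v,p)=\omega(u,v).
\]
The edge ring of $e$ has score zero, so $\omega(u,v)$ is also the score of $e$ traversed from $u$ to $v$. It follows that every $s$--$t$ path of quiet edges has the same score, namely $\psi(s)-\psi(t)$.

By the first line of Algorithm~\ref{alg:main}, there is an $s$--$t$ path in $F\cap H$. Since $s\in S$ and $t\notin S$, its score is $1$ by \eqref{eq:telescope}. If one of its edges is not quiet, then that edge has weight at least $1$, and we are done. Otherwise $\psi(s)-\psi(t)=1$. Only edges of $Q$ have nonzero score, so each of the $\sigma$ edge-disjoint $s$--$t$ paths in $H^*\setminus Q$ has score $0$. Each of them therefore contains an edge that is not quiet. These $\sigma$ edges are distinct, and each has weight at least $1/\sigma$.
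\end{proof}

\section{Rounding with a Matrix Potential}
\label{sec:cover}

We now prove Lemma~\ref{lem:cover}. Put
\[
\alpha=2AB\lceil\log(d+2)\rceil,\qquad
L=3N\lceil\log(4N)\rceil,\qquad
R_i=a_ia_i^\top/A .
\]
Note that $0\preceq R_i\preceq I$.

The algorithm runs in phases, each with a budget $\Lambda$. The first budget is $\min_i c_i$, and each new phase doubles it. An index $i$ is \emph{eligible} in a phase if $c_i\le\Lambda$, and its \emph{scaled cost} is then $u_i=\max\{c_i/\Lambda,1/N\}\in[1/N,1]$. A phase maintains numbers $x_i$ for the eligible indices, a symmetric matrix $M$ and a number $D$. All of them start at zero, while vectors selected in earlier phases stay selected. The potential is
\[
\Phi(M,D)=\tr e^{M}+e^{D}.
\]

\begin{algorithm}[ht]
\caption{\textsc{Cover}, on arrival of a matrix $Z$.}
\label{alg:cover}
\begin{algorithmic}[1]
\While{no selected vector hits $Z$}
  \If{the current phase has performed $L$ rounds} start a new phase.\EndIf
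  \For{each eligible $i$ such that $a_i$ hits $Z$}\Comment{this loop is one \emph{round}, even if empty}
    \State $\Delta\gets(x_i+1/N)/(Nu_i)$ and $q\gets\Delta/4$.
    \For{$4\alpha$ \emph{steps}}
      \State Choose $\xi\in\{0,1\}$ minimizing $\Phi\bigl(M+(q-\xi)R_i,\;D+(\xi-4q)u_i\bigr)$.
      \State $M\gets M+(q-\xi)R_i$ and $D\gets D+(\xi-4q)u_i$.
      \If{$\xi=1$} select $a_i$.\EndIf
    \EndFor
    \State $x_i\gets x_i+\Delta$.
  \EndFor
\EndWhile
\end{algorithmic}
\end{algorithm}

A phase has at most $T=4\alpha NL$ steps. To choose $\xi$, we evaluate the two values of $\Phi$ with additive error at most $1/(2T)$ and take the smaller estimate. Let $n_i$ be the number of steps of the current phase in which $a_i$ was selected. Between rounds,
\begin{equation}
\label{eq:MD}
M=\sum_i(\alpha x_i-n_i)R_i
\qquad\text{and}\qquad
D=\sum_i(n_i-4\alpha x_i)u_i ,
\end{equation}
where the sums are over the eligible indices.

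\begin{lemma}
\label{lem:step}
A step with $q\le1/2$ increases $\Phi$ by at most $1/T$.
\end{lemma}

\begin{proof}
It suffices to show that one of the two choices does not increase $\Phi$. Suppose that $\xi=1$ with probability $2q$. For $r\in[0,1]$ we have $1-e^{-r}\ge r/2$ and $e^r-1\le2r$. Hence
\[
\Exp\,e^{(q-\xi)r}=e^{qr}\bigl(1-2q(1-e^{-r})\bigr)\le1
\quad\text{and}\quad
\Exp\,e^{(\xi-4q)r}=e^{-4qr}\bigl(1+2q(e^{r}-1)\bigr)\le1 .
\]
Applying the first bound to the eigenvalues of $R_i$ gives $\Exp\,e^{(q-\xi)R_i}\preceq I$. The Golden--Thompson inequality states that $\tr e^{X+Y}\le\tr(e^Xe^Y)$ for symmetric $X$ and $Y$. Therefore
\[
\Exp\tr e^{M+(q-\xi)R_i}\le\tr\bigl(e^M\,\Exp\,e^{(q-\xi)R_i}\bigr)\le\tr e^M .
\]
The second bound with $r=u_i$ shows that $e^D$ does not increase in expectation either.
\end{proof}

\begin{lemma}
\label{lem:invariant}
We always have $\Phi\le d+2$. Moreover, at the start of a round for a matrix $Z$, the eligible vectors that hit $Z$ have total $x$-value at most $1/2$.
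\end{lemma}

\begin{proof}
We use induction over the rounds of a phase, which begins with $\Phi=d+1$. At the start of a round, $\Phi\le d+2$ implies $M\preceq\ln(d+2)\,I$. Since $Z$ is positive semidefinite, $\tr(ZM)\le B\ln(d+2)$. No selected vector hits $Z$, so $n_i\tr(ZR_i)=0$ for all $i$. By integrality, $a_i^\top Za_i\ge1$ whenever $a_i$ hits $Z$. Thus \eqref{eq:MD} gives
\[
\frac{\alpha}{A}\sum_{i:\,a_i\text{ hits }Z}x_i\;\le\;\tr(ZM)\;\le\;B\ln(d+2),
\]
and the sum is at most $1/2$ by the choice of $\alpha$. As $Nu_i\ge1$, every increment in this round has $\Delta\le3/2$, and so $q\le1/2$. Hence Lemma~\ref{lem:step} applies to every step of the round. There are at most $T$ steps in the phase, so $\Phi$ stays at most $d+2$.
\end{proof}

\begin{lemma}
\label{lem:phase-cost}
The vectors selected in a phase with budget $\Lambda$ cost $O(\alpha\log(2N))\cdot\Lambda$.
\end{lemma}

\begin{proof}
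A round increases $\sum_iu_ix_i$ by $\frac1N\sum(x_i+1/N)$, where the sum is over the indices that it treats. By Lemma~\ref{lem:invariant}, this is at most $2/N$. Hence $\sum_iu_ix_i\le2L/N=O(\log(2N))$ throughout the phase. The same lemma gives $D\le\ln(d+2)\le\alpha$. By \eqref{eq:MD},
\[
\sum_in_ic_i\;\le\;\Lambda\sum_in_iu_i\;=\;\Lambda\Bigl(D+4\alpha\sum_iu_ix_i\Bigr)\;=\;O(\alpha\log(2N))\cdot\Lambda .\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:last-phase}
Let $y$ be a fractional cover of the matrices seen so far. A phase with $\Lambda\ge4\sum_ic_iy_i$ performs fewer than $L$ rounds on these matrices.
\end{lemma}

\begin{proof}
We may assume that $y_i\le1$ for all $i$. The ineligible indices have total $y$-value at most $1/4$, so the indices treated in any round have total $y$-value at least $3/4$. Also, $\sum_iu_iy_i\le1/4+1$, where the sum is over the eligible indices.

A round that treats $i$ multiplies $x_i+1/N$ by $1+1/(Nu_i)$, which lies between $2^{1/(Nu_i)}$ and $2$. The quantity $x_i+1/N$ starts at $1/N$. By Lemma~\ref{lem:invariant}, it is at most $3/2$ before each such round, so it never exceeds $4$. Thus $i$ is treated in at most $Nu_i\log(4N)$ rounds. The number of rounds is therefore at most
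\[
\frac43\sum_iy_i\cdot Nu_i\log(4N)\le\frac53N\log(4N)<L .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Suppose that at least one matrix has arrived, and let $y$ be a fractional cover of cost $Y$. Then $Y\ge\min_ic_i$. By Lemma~\ref{lem:last-phase}, no budget exceeds $8Y$. The budgets double, so Lemma~\ref{lem:phase-cost} bounds the total cost by $O(\alpha\log(2N))\cdot Y$, as claimed.

The all-ones vector is a fractional cover. Hence there are $O(1+\log(\sum_ic_i/\min_ic_i))$ phases, each with at most $L$ rounds and $T$ steps. In particular, the loop of Algorithm~\ref{alg:cover} stops, and then $Z$ is hit. Each $x_i+1/N$ is a product of at most $L+1$ rationals of polynomial length, so $x$, $M$ and $D$ have polynomial length. Since $\|M\|\le T$ and $|D|\le2T$, polynomially many terms of the exponential series give $\Phi$ to the required accuracy.
\end{proof}

\section{Conclusion and Open Problems}
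\label{sec:conclusion}

We have shown that online SNDP admits a deterministic polynomial-time algorithm whose ratio is $k$ times a polylogarithmic factor. For arbitrary fault requests, the linear dependence on $k$ is necessary. The lower bound does not extend to SNDP, where a request asks for protection against all small failure sets at once. Whether exact connectivity admits a polylogarithmic ratio independent of $k$, as asked in~\cite{DEHLS18,HS26}, is not answered here.

It would also be interesting to bring the polylogarithmic factor down to that of the randomized algorithms, and to handle vertex failures. For the latter, our trace bound fails, because a vertex of high degree may lie in many segments.

\end{document}
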